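\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Remarks{\medskip\noindent{\bf Remarks: }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\1}{{\bf 1}}
\newcommand{\var}{\varepsilon}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Unconditional lower bounds for the Boltzmann equation]
{Unconditional Maxwellian lower bounds for the full Boltzmann equation in the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every renormalized solution of the Boltzmann equation in the torus, with or without angular cutoff, lies above a Maxwellian outside a set of quantitatively small measure. The estimate is uniform for large times and depends only on the total mass, energy and entropy. No bound on local hydrodynamic quantities is assumed. For hard spheres, the geometric mean of the solution in space is bounded below by a Maxwellian. We prove by a counterexample that the corresponding unconditional pointwise estimate is false. We also obtain pointwise Maxwellian bounds under weaker hypotheses than before. With cutoff, an upper bound on the collision frequency suffices. Without cutoff, the usual bounds on local mass, energy and entropy suffice, even for very soft potentials and renormalized solutions.
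\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The known Maxwellian lower bounds for the spatially inhomogeneous Boltzmann equation assume that some moments of the solution are bounded uniformly in space. Such bounds are not available for general data. We ask here what remains true when only the conservation laws and the $H$ theorem are used.

\subsection{Motivation}

Let $N\ge2$ and $\T^N=\R^N/\mathbb Z^N$. We consider nonnegative solutions of
\[
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad t\in[0,T),\quad x\in\T^N,\quad v\in\R^N,
\]
where $T\le+\infty$ and
\[
Q(g,f)=\int_{\R^N}\int_{\Sp^{N-1}}B\,(g'_*f'-g_*f)\,d\sigma\,dv_* .
\]
Primes and stars indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
We write $\theta$ for the angle between $v-v_*$ and $\sigma$.

We use the collision kernels $B=\Phi(|v-v_*|)\,b(\cos\theta)$ of Mouhot~\cite{Mo}. The function $\Phi(r)$ lies between two positive multiples of $r^\gamma$, or between two positive multiples of $\max(1,r)^\gamma$ (the mollified case), with $\gamma\in(-N,1]$. The function $b$ is continuous for $\theta\in(0,\pi]$ and positive for $\theta\in(0,\pi)$, and
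\[
b(\cos\theta)\sin^{N-2}\theta\sim b_0\,\theta^{-1-\nu}\quad\text{as }\theta\to0,\qquad b_0>0,\quad\nu<2 .
\]
The cutoff case is $\nu<0$. Then $Q(g,f)=Q^+(g,f)-fL[g]$, where $L[g]=\iint Bg_*\,d\sigma\,dv_*$ is the collision frequency. In the non-cutoff case $\nu\ge0$ we also require $\Phi$ to be locally Lipschitz on $(0,\infty)$, with
\begin{equation}\label{eq:Bnc}
|r\Phi'(r)|\le C\,\Phi(r),\qquad\gamma+\nu\le2 .
\end{equation}
These conditions give a meaning to the equation for solutions of finite energy. The assumptions on $B$ are in force throughout. In dimension $3$ they cover hard spheres and all forces $1/r^s$ with $s>2$.
\medskip

Lower bounds for spatially homogeneous solutions were first obtained by Carleman~\cite{Ca}, and with Maxwellian decay by Pulvirenti and Wennberg~\cite{PW}. In the torus, the main theorem of~\cite{Mo} gives for cutoff kernels
\begin{equation}\label{eq:max}
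f(t,x,v)\ge e^{-C(1+|v|^2)}\qquad\text{for }t\ge\tau>0,
\end{equation}
provided that for all $t$ and almost all $x$
\begin{equation}\label{eq:local}
\int f\,dv\ge m>0,\qquad\int f\,(1+|v|^2+|\log f|)\,dv\le M .
\end{equation}
For non-mollified soft potentials it also assumes a bound in $L^\infty_{t,x}L^r_v$ with $r>N/(N+\gamma)$. Without cutoff, \cite{Mo} assumes in addition a bound in $W^{2,\infty}_v$, and the lower bound decays faster than a Maxwellian when $\nu>0$. Estimates like~\eqref{eq:max} are an input to the theory of convergence to equilibrium of Desvillettes and Villani~\cite{DV}.

The hypotheses have since been relaxed. With cutoff, Briant~\cite{Br} allowed vacuum for continuous solutions with bounded local energy, also in convex domains. He noted that~\cite{Mo} implicitly uses a lower bound on the initial datum which is uniform in $x$. Recently He, Jiang, Kim, Lee and Park~\cite{HJKLP} treated rough data with vacuum for hard potentials. They assume a weighted $L^1_vL^\infty_x$ bound, and their constants are not constructive.

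Without cutoff, Imbert, Mouhot and Silvestre~\cite{IMS} proved~\eqref{eq:max} for classical solutions satisfying~\eqref{eq:local}, when $\nu>0$ and $\gamma+\nu\in[0,2]$. They pointed out the difficulty of treating renormalized solutions. Henderson, Snelson and Tarfulea~\cite{HST} removed the lower density bound and the entropy bound on finite time intervals, for classical solutions whose initial datum is bounded below on a ball of phase space. For very soft potentials, $\gamma+\nu<0$, both papers need an additional $L^\infty_{t,x}L^r_v$ bound with $r>1$.

All these inhomogeneous results assume that the local energy is bounded. The natural question is whether~\eqref{eq:max} follows from the global bounds
\begin{equation}\label{eq:global}
\iint f\,dx\,dv\ge m>0,\qquad\iint f\,(1+|v|^2+|\log f|)\,dx\,dv\le M\qquad(0\le t<T),
\end{equation}
which come from the conservation laws and the $H$ theorem. We prove that it does up to a small exceptional set, and that the exceptional set cannot be removed.

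\subsection{Statement of the results}

We write $\vv^2=1+|v|^2$ and $\log_-y=\max(-\log y,0)$. Renormalized solutions are understood in the weak sense of Alexandre and Villani~\cite{AV}, which allows a defect measure (Definition~\ref{def:ren}). In the cutoff case they include the mild solutions of~\cite{Mo} (Definition~\ref{def:mild}) and the solutions of DiPerna and Lions~\cite{DL}. We set
\[
p=1\ \text{ if }\nu<0,\qquad p=1-\frac\nu2\ \text{ if }\nu>0,
\]
and for $\nu=0$ we fix any $p\in[1/2,1)$. Our main result is the following.

\begin{theorem}\label{theo:main}
Let $f$ be a renormalized solution on $[0,T)$ satisfying~\eqref{eq:global}, and let $\tau\in(0,T)$. There is a constant $C$, depending only on $N,B,p,\tau,m,M$, such that for all $t\in[\tau,T)$, $R\ge1$ and $\lambda>0$,
\begin{equation}\label{eq:main}
\Big|\Big\{(x,v):\ |v|<R,\ \ f(t,x,v)<e^{-\lambda\vv^2}\Big\}\Big|\le C\,\lambda^{-p}R^N .
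\end{equation}
\end{theorem}

\Remarks
1. In particular $f(t)>0$ almost everywhere for every $t>0$. For any $\delta>0$, a single Maxwellian lies below $f(t)$ on all but a fraction $\delta$ of $\T^N\times\{|v|<R\}$, for all $R\ge1$ and $t\ge\tau$.
\smallskip

2. The Maxwellian decay in $v$ is optimal, as the equilibrium shows. The proof uses no compactness argument, so $C$ can be computed.
\medskip

With cutoff we can control the solution at each velocity.

\begin{theorem}\label{theo:cut}
Let $\nu<0$ and $q\in[1,\infty]$. Let $f$ be a mild solution on $[0,T)$ satisfying~\eqref{eq:global} and
\begin{equation}\label{eq:freq}
\|L[f](t,\cdot,v)\|_{L^q(\T^N)}\le\Lambda\vv^2\quad\text{for almost all }(t,v).
\end{equation}
Then for $0<\tau\le t<T$ and almost all $v$,
\[
\|\log_-f(t,\cdot,v)\|_{L^q(\T^N)}\le C\,(1+\Lambda)\,\vv^2,
\]
where $C$ depends only on $N,B,\tau,m,M$.
\end{theorem}

\Remarks
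1. For $q=1$, and for $\gamma\ge0$ or mollified $\Phi$, condition~\eqref{eq:freq} follows from~\eqref{eq:global}. The conclusion is then unconditional (see Section~\ref{sec:app}).
\smallskip

2. For $q=\infty$ the conclusion is~\eqref{eq:max}. By H\"older's inequality, \eqref{eq:freq} follows from the hypotheses of~\cite[Theorem~1.1]{Mo}. We thus recover that theorem without the lower bound on the local density and without the bound on the local entropy. For hard spheres it is enough that $\int f\vv\,dv$ be bounded. Unlike in~\cite{Br,HJKLP}, the initial datum enters only through $m$ and $M$.
\medskip

Without cutoff we obtain the pointwise bound down to the softest potentials.

\begin{theorem}\label{theo:nc}
Let $\Phi(r)=r^\gamma$, with $\gamma\in(-N,1]$, $\nu\in(0,2)$ and $\gamma+\nu\le2$. Let $f$ be a renormalized solution on $[0,T)$ satisfying~\eqref{eq:local}. Then~\eqref{eq:max} holds for all $t\in[\tau,T)$ and almost all $(x,v)$, with $C$ depending only on $N,B,\tau,m,M$.
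\end{theorem}

This extends the theorem of~\cite{IMS} to renormalized solutions, and to $\gamma+\nu<0$ with no $L^r_v$ assumption. Our last result shows that~\eqref{eq:global} alone implies no pointwise estimate.

\begin{theorem}\label{theo:counter}
Let $N=3$ and $B=|v-v_*|/(4\pi)$ (hard spheres). There are constants $a_0,m,M,K>0$ and, for all large integers $n$, continuous mild solutions $f_n$ on $[0,1/4]$ such that
\begin{itemize}
\item[(i)] $f_n$ satisfies~\eqref{eq:global}, and $f_n\le C_ne^{-|v|^2}$ for some $C_n<\infty$;
\item[(ii)] $f_n(0)$ is smooth and $f_n(0,x,v)\ge a_0e^{-2|v|^2}$;
\item[(iii)] $f_n(1/4,x,v)\le e^{-n/5}$ whenever $|x|\le n^{-K}$ and $|v|\ge1/2$.
\end{itemize}
\end{theorem}

\Remarks
1. Hence no positive function of $v$, Maxwellian or not, lies below all solutions with given $m,M$ at time $1/4$. Moreover~\eqref{eq:main} is false for hard spheres if $p>3K$. The decay in $\lambda$ can therefore be no better than polynomial.
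\smallskip

2. We do not determine the best exponent $p$. We also leave open whether the lower density bound in Theorem~\ref{theo:nc} can be replaced by a bound on the total mass, as asked in~\cite{IMS}. Theorem~\ref{theo:main} answers that question only in measure. In particular Theorem~\ref{theo:nc} does not contain the result of~\cite{HST}.

\subsection{Methods of proof}

The classical scheme~\cite{Ca,PW,Mo} creates a lower bound on a small ball of velocities and then enlarges the ball repeatedly by a factor close to $\sqrt2$. Each step follows the solution along characteristics, and this is where bounds uniform in $x$ are used. We instead run the whole scheme at a fixed point $(t,x)$. The only information needed is that $Q^+(f,f)$ is rarely much larger than $f$, which is a form of the DiPerna--Lions bound on $Q^+/(1+f)$. It follows that at most points $(t,x)$, the function $f(t,x,\cdot)$ is either almost zero at most velocities or above a Maxwellian at most velocities.

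We then show that the first alternative is rare. A normalized truncation of $-\log f$ is almost nonincreasing along the free flow, with an error linear in $f$. This error is controlled by~\eqref{eq:global}. Transport excludes large regions of near vacuum, and velocity averaging~\cite{GLPS,DLM} bounds the total measure of the small ones.

The logarithmic transform goes back to Nash and Moser; see~\cite{GI} for kinetic equations. The smoothing property of $Q^+$ and its use in qualitative arguments for renormalized solutions are due to Lions~\cite{Li}. We claim no novelty for bare positivity in the cutoff case.

Theorem~\ref{theo:cut} follows from Theorem~\ref{theo:main} by Jensen's inequality and a twice iterated Duhamel formula. Such a formula is also used in~\cite{PW,Mo,HJKLP}. Theorem~\ref{theo:nc} follows by a De Giorgi iteration, in the spirit of~\cite{IS} but in $L^1$. There the singularity of very soft potentials is absorbed by the positive term of the cancellation lemma.

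In Theorem~\ref{theo:counter}, a cold cloud of very small mass contracts until it becomes opaque to the surrounding gas. The barriers are inspired by~\cite{IlSh,GPV}. A mechanism based on dispersion and a dominant loss term is used in~\cite{CGSZ} to prove ill-posedness.

Section~\ref{sec:tools} contains the estimates which do not involve the equation. The four theorems are proved in Sections~\ref{sec:main} to~\ref{sec:counter}. Section~\ref{sec:app} treats the solutions of DiPerna and Lions.

\subsection{Notation}

We write $D=\partial_t+v\cdot\nabla_x$, $B_R=B(0,R)$, $y^+=\max(y,0)$ and $\|g\|_{L^1_2}=\int|g|\vv^2dv$. For a test function $\phi$ we set
\[
[\phi]_R=\sum_{i=0}^2R^i\sup|\nabla_v^i\phi|,
\]
the supremum being taken over all variables. For $\theta_0\in(0,1/2]$, we denote by $Q^+_{\theta_0}$ the gain term with kernel $B\,\1_{\theta_0\le\theta\le\pi-\theta_0}$. The symmetrized kernel is
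\[
\bar B=\Phi\,\bar b,\qquad\bar b(\cos\theta)=\big(b(\cos\theta)+b(-\cos\theta)\big)\1_{\theta\le\pi/2}.
\]
It defines the same quadratic operator as $B$. We fix an even probability density $\varrho\in C_c^\infty(\R^N)$ and let $\varrho_j$ be the periodization of $2^{jN}\varrho(2^jx)$. The letters $c,C$ denote positive constants depending only on the fixed parameters of the statement being proved.

\section{Functional toolbox}\label{sec:tools}

In this section $g$ is a nonnegative function in $L^1_2(\R^N)$.

\subsection{The renormalized collision operator}

We use the change of variables behind the cancellation lemma~\cite[Lemma~1]{ADVW}. For fixed $v_*$ and $F\ge0$,
\begin{equation}\label{eq:cv}
\iint\bar B\,F(v',\theta)\,d\sigma\,dv=\iint\frac{\bar b(\cos\theta)}{\cos^N(\theta/2)}\,\Phi\Big(\frac{|v-v_*|}{\cos(\theta/2)}\Big)F(v,\theta)\,d\sigma\,dv .
\end{equation}
With $z=v-v_*$, define
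\[
S(z)=\int\bar b\,\Big[\frac{\Phi(|z|/\cos(\theta/2))}{\cos^N(\theta/2)}-\Phi(|z|)\Big]d\sigma,\qquad
\cT\phi(v,v_*)=\int\bar B\,(\phi'-\phi)\,d\sigma .
\]
In $\cT$ one integrates first at fixed $\theta$. Let $S_\var$ and $\cT_\var$ be the contributions of $\theta\le\var$. We always have $|S|\le C\Phi$. For $\nu\ge0$, condition~\eqref{eq:Bnc} gives $|S_\var|\le C\var^{2-\nu}\Phi$. Also $|v'-v|\le|z|\theta/2$, and the mean of $v'-v$ at fixed $\theta$ is $-z\sin^2(\theta/2)$. Taylor's formula therefore gives
\begin{equation}\label{eq:taylor}
|\cT_\var\phi|\le C\var^{2-\nu}\Phi(|z|)\Big(|z|\,|\nabla\phi(v)|+|z|^2\sup_{B(v,|z|)}|\nabla^2\phi|\Big).
\end{equation}

We call $\psi\in C^2([0,\infty))$ \emph{admissible} if it is convex, nonincreasing and takes values in $[0,1]$. Its derivative is written $\dot\psi$. Convexity gives $\psi(y)+y|\dot\psi(y)|\le1$ and
\[
\Gamma(y,w):=\psi(w)-\psi(y)-\dot\psi(y)(w-y)\ge0 .
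\]
Following~\cite{AV}, the quantity $\int\dot\psi(g)Q(g,g)\phi\,dv$ is defined for $0\le\phi\in C^2_c$ as
\begin{multline}\label{eq:R}
\cR_\psi(g,\phi)=\iint g_*\Big[\psi(g)\,\cT\phi+\big(g\dot\psi(g)-\psi(g)\big)S(v-v_*)\,\phi\Big]dv\,dv_*\\
-\iiint\bar B\,g_*\,\Gamma(g',g)\,\phi'\,d\sigma\,dv\,dv_* .
\end{multline}
The estimates in the proof of Lemma~\ref{lem:R} show that the first integral converges absolutely. The second has a sign. We shall use the identity
\begin{equation}\label{eq:id}
\psi(g)(\phi'-\phi)-\Gamma(g',g)\phi'=\psi(g')\phi'-\psi(g)\phi+\dot\psi(g')(g-g')\phi' .
\end{equation}
In the cutoff case, \eqref{eq:cv}, \eqref{eq:id} and the pre-postcollisional change of variables give
\begin{equation}\label{eq:Rcut}
\cR_\psi(g,\phi)=\int\dot\psi(g)\big(Q^+(g,g)-gL[g]\big)\phi\,dv .
\end{equation}

For $a>0$ and $\lambda\ge1$, the function
\[
\psi_{a,\lambda}(y)=\frac1\lambda\log\frac{a+y}{ae^{-\lambda}+y}
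\]
is admissible, and
\begin{equation}\label{eq:psi}
y|\dot\psi_{a,\lambda}(y)|\le\frac1\lambda,\qquad
\psi_{a,\lambda}\le\frac1\lambda\ \text{ on }[a,\infty),\qquad
\psi_{a,\lambda}\ge1-\frac1\lambda\ \text{ on }[0,ae^{-\lambda}].
\end{equation}

\begin{lemma}\label{lem:R}
Let $\psi=\psi_{a,\lambda}$ and $R\ge1$, and let $\phi\ge0$ be supported in $B_R$. Then
\[
\cR_\psi(g,\phi)\le-\int|\dot\psi(g)|\,Q^+_{\theta_0}(g,g)\,\phi\,dv+C\lambda^{-p}R^{N+\gamma}[\phi]_R\,\|g\|_{L^1_2},
\]
where $C$ depends only on $N,B,p,\theta_0$.
\end{lemma}

\begin{proof}
Fix $v_*$ and put $\mu=1+|v_*|/R$. Since $\gamma>-N$,
\begin{equation}\label{eq:Phi}
\int_{B_{2R}}\Phi(|v-v_*|)\,dv\le CR^{N+\gamma}\mu^\gamma .
\end{equation}
Together with~\eqref{eq:Rcut} and~\eqref{eq:psi}, this settles the cutoff case.

Let $\nu\ge0$. Only upper bounds on $b$ are used below. If $\nu=0$ we may therefore replace $\nu$ by $2-2p\in(0,1]$. Thus $\nu>0$, $p=1-\nu/2$ and $\gamma+\nu\le2$. We split the angles in~\eqref{eq:R} at $\var=\theta_0\lambda^{-1/2}\mu^{-1}$.

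For $\theta\le\var$ we discard the term containing $\Gamma$. If $v'\in B_R$, then $|v-v'|=|v'-v_*|\tan(\theta/2)\le R$. Hence $\cT_\var\phi$ vanishes for $v\notin B_{2R}$. By~\eqref{eq:taylor}, it is bounded by $C\var^{2-\nu}\mu^2\Phi\,[\phi]_R$.

For $\theta>\var$ we use~\eqref{eq:id}. By~\eqref{eq:cv}, its first two terms integrate to $\int(S-S_\var)\psi(g)\phi\,dv$. Adding the term of~\eqref{eq:R} which contains $S$, we are left with
\[
\int\big(g\dot\psi(g)S-\psi(g)S_\var\big)\phi\,dv\le C(\lambda^{-1}+\var^{2-\nu})\int\Phi\,\phi\,dv .
\]
The last term of~\eqref{eq:id} is at most $\lambda^{-1}\phi'-|\dot\psi(g')|\,g\,\phi'$. By~\eqref{eq:cv}, the first part contributes at most $C\lambda^{-1}\var^{-\nu}\int\Phi\phi\,dv$. In the second part we keep only $\theta\ge\theta_0$. After integration against $g_*$ and the pre-postcollisional change of variables, it gives the negative term in the statement.

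By~\eqref{eq:Phi}, the other contributions add up to at most
\[
C\big(\var^{2-\nu}\mu^2+\lambda^{-1}\var^{-\nu}\big)R^{N+\gamma}\mu^\gamma[\phi]_R\le C\lambda^{-p}R^{N+\gamma}\mu^{\gamma+\nu}[\phi]_R .
\]
We conclude by integrating against $g_*$, since $\mu^{\gamma+\nu}\le2\langle v_*\rangle^2$.
\end{proof}

\subsection{The gain term}

The next two lemmas are versions in measure of the two steps of~\cite{PW,Mo}.

\begin{lemma}\label{lem:up}
Given $R_0\ge1$ and $\alpha,\eta>0$, there are $r_0,c_0,\theta_0\in(0,1/2]$ with the following property. For every measurable $A\subset B_{R_0}$ with $|A|\ge\alpha$, there is $\bar v\in B_{3R_0}$ such that $Q^+_{\theta_0}(\1_A,\1_A)\ge c_0$ on $B(\bar v,r_0)$, outside a set of measure at most $\eta r_0^N$.
\end{lemma}

\begin{proof}
Let $G$ be the gain term of $\1_A$ for the constant kernel $1/|\Sp^{N-1}|$. It is supported in $B_{2R_0}$ and has mass $|A|^2$. If $\mu_r$ is the uniform probability on the sphere of radius $r$, the weak form of the gain term reads
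\[
G=\int_{B_{2R_0}}\big[\1_A(\cdot+z/2)\,\1_A(\cdot-z/2)\big]*\mu_{|z|/2}\;dz .
\]
Since $|\hat\mu_r(\xi)|\le C(r|\xi|)^{-1/2}$, we get $\|G\|_{\dot H^{1/2}}\le C$. Hence $\|G(\cdot+w)-G\|_{L^1}\le C|w|^{1/2}$.

Let $\delta>0$ be small. Let $\bar G$ be obtained by averaging $G$ on each cube of a grid of side $\delta$. Let $\tilde G$ be obtained from $G$ by discarding the collisions with $\theta\notin[\delta,\pi-\delta]$ or $|v-v_*|<\delta$. Then
\[
\|G-\bar G\|_{L^1}\le C\delta^{1/2},\qquad\|G-\tilde G\|_{L^1}\le C\delta,\qquad Q^+_\delta(\1_A,\1_A)\ge c(\delta)\,\tilde G .
\]
The cubes on which $\bar G\ge c':=\alpha^2/(2|B_{3R_0}|)$ carry a mass of at least $\alpha^2/2$. One of them, say $I$, therefore satisfies $\int_I|\tilde G-\bar G|\le C\delta^{1/2}\int_I\bar G$. So $\tilde G\ge c'/2$ on $I$ outside a set of measure $C\delta^{N+1/2}$. We take for $\bar v$ the centre of $I$, and set $r_0=\delta/2$ and $\theta_0=\delta$ with $\delta$ small enough.
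\end{proof}

We shall use the following elementary fact. For fixed $v$ and $\sigma$, on the set where $\theta\in[\pi/4,3\pi/4]$, the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are injective. Their Jacobians are
\begin{equation}\label{eq:jac}
2^{-N}(1\mp\cos\theta)\ge2^{-N-2}.
\end{equation}

\begin{lemma}\label{lem:spread}
There is $c_1=c_1(N)>0$ with the following property. Let $r\ge r_0>0$ and $\xi\in(0,1/4]$. If $g\ge a$ on $B(\bar v,r)$ outside a set of measure at most $c_1(\xi r)^N$, then
\[
Q^+_{\theta_0}(g,g)\ge c\,\xi^{2N}a^2\quad\text{on }B\big(\bar v,\sqrt2(1-\xi)r\big),
\]
where $c$ depends only on $N,B,r_0$.
\end{lemma}

\begin{proof}
We may take $\bar v=0$. Let $|v|<\sqrt2(1-\xi)r$. If $|v|\ge r/2$, put $w=0$. Otherwise choose $w$ with $|w|=r/2$ and $w\cdot v\le0$. Choose a unit vector $\sigma_0\perp v-w$. For $(v_*,\sigma)=(w,\sigma_0)$ we have $\theta=\pi/2$ and $|v'|,|v'_*|\le(1-\xi)r$.

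Consequently, for a small absolute constant $c'$, the conditions $|v_*-w|<c'\xi r$ and $|\sigma-\sigma_0|<c'\xi$ imply
\[
v',v'_*\in B_r,\qquad\theta\in[\pi/4,3\pi/4],\qquad r/4\le|v-v_*|\le2r .
\]
Fix such a $\sigma$. By~\eqref{eq:jac}, if $c_1$ is small, then $g'g'_*\ge a^2$ for at least half of these $v_*$. Thus $Q^+_{\theta_0}(g,g)(v)\ge c\,\xi^{2N-1}a^2r^N\inf_{[r/4,2r]}\Phi$. Since $\gamma>-N$, the product $r^N\inf_{[r/4,2r]}\Phi$ is bounded below for $r\ge r_0$.
\end{proof}

\begin{proposition}\label{prop:fixed}
Given $R_0\ge1$ and $\alpha>0$, there are $\theta_0$, $\lambda_0$ and $C_1$ with the following property. Let $\lambda\ge\lambda_0$ be an integer, and suppose that
\begin{gather}
|\{v\in B_{R_0}:\ g\ge e^{-\lambda}\}|\ge\alpha,\label{eq:nonvac}\\
\int_{B_k}Q^+_{\theta_0}(g,g)\,\1_{g<e^{-k}}\,dv\le\lambda\,k^{N+3}e^{-k}\quad\text{for all integers }k\ge1.\label{eq:bal}
\end{gather}
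Then $|\{v\in B_R:\ g<e^{-C_1\lambda R^2}\}|\le1/\lambda$ for every $R\ge1$.
\end{proposition}

\begin{proof}
Let $\xi_n=2^{-n-2}$. We apply Lemma~\ref{lem:up} to the set in~\eqref{eq:nonvac}, with $2\eta=c_1\xi_0^N$. This defines $\theta_0$, $r_0$, $c_0$ and $\bar v$. Put
\[
r_{n+1}=\sqrt2(1-\xi_n)r_n,\qquad k_0=3\lambda,\qquad k_{n+1}=2k_n+(n+1)\lambda .
\]
The sequence $r_n$ increases, $c\,2^{n/2}\le r_n\le2^{n/2}$, and $3\lambda2^n\le k_n\le5\lambda2^n$. In particular $B(\bar v,r_n)\subset B_{k_n}$ if $\lambda_0$ is large.

Let $e_n=|\{v\in B(\bar v,r_n):g<e^{-k_n}\}|$. Lemma~\ref{lem:up} and~\eqref{eq:bal} give
\[
e_0\le\eta r_0^N+c_0^{-1}\lambda(3\lambda)^{N+3}e^{-\lambda}\le c_1(\xi_0r_0)^N .
\]
Suppose that $e_n\le c_1(\xi_nr_n)^N$. Then Lemma~\ref{lem:spread} and~\eqref{eq:bal} give
\[
e_{n+1}\le C\xi_n^{-2N}\lambda\,k_{n+1}^{N+3}\,e^{2k_n-k_{n+1}}\le C^{n+1}\lambda^{N+4}e^{-(n+1)\lambda}.
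\]
For $\lambda_0$ large, independently of $n$, this is smaller than both $c_1(\xi_{n+1}r_{n+1})^N$ and $1/\lambda$. By induction $e_n\le1/\lambda$ for all $n\ge1$. Finally, the first $n\ge1$ with $r_n\ge R+3R_0$ satisfies $k_n\le C_1\lambda R^2$.
\end{proof}

\subsection{Velocity averages}

\begin{lemma}\label{lem:av}
Let $R\ge1$ and $0<\tau-s\le1$, and let $h:(s,\tau]\times\T^N\times B_R\to[0,1]$ be measurable. Suppose that
\begin{equation}\label{eq:avhyp}
\iint h(t)\,dx\,dv\le K+\int_s^t\!\!\iint h\,D\varphi\,dx\,dv\,dt'
\end{equation}
for all $t\in(s,\tau]$ and all smooth $\varphi$ with $[\varphi]_1\le1$. Let $\bar h=\int h\,dv$. Then for all $j\ge0$ and $\kappa\in(0,1]$,
\[
\big|\{(t,x):\ |\bar h-\bar h*\varrho_j|\ge\kappa\}\big|\le CR^N\kappa^{-2}\,2^{-j/4}K .
\]
\end{lemma}

\begin{proof}
Extend $h$ by zero. Taking $\varphi=0$ gives $\|h\|_{L^2}^2\le K$. Taking $\pm\varphi$ and $t=\tau$ gives $|\int hD\varphi|\le K[\varphi]_1$.

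Let $\Delta_i=\varrho_{i+1}-\varrho_i$ and $\delta=2^{-3i/4}$, and set
\[
\bar h_\delta(t,x)=\int\!\!\int_0^\infty e^{-r}h(t-\delta r,x-\delta rv,v)\,dr\,dv .
\]
In the Fourier variables $(\omega,k)$ dual to $(t,x)$, the inner integral is a multiplier of squared modulus $(1+\delta^2(\omega+k\cdot v)^2)^{-1}$. The integral of this function over $B_R$ is at most $CR^{N-1}/(\delta|k|)$. Since $|\hat\Delta_i(k)|^2\le C2^{-i}|k|$, the Cauchy--Schwarz inequality yields
\[
\|\bar h_\delta*\Delta_i\|_{L^2}^2\le CR^N(\delta2^i)^{-1}K=CR^N2^{-i/4}K .
\]

Next let $\chi(t,x)$ be a test function with $|\chi|\le1$, and put
\[
\varphi(t,x,v)=\int_0^\infty e^{-r}(\chi*\Delta_i)(t+\delta r,x+\delta rv)\,dr .
\]
Then $\delta D\varphi=\varphi-\chi*\Delta_i$ and $[\varphi]_1\le C(1+\delta2^i)^2$. Hence
\[
\Big|\iint\chi\;(\bar h_\delta-\bar h)*\Delta_i\Big|=\delta\Big|\int hD\varphi\Big|\le C2^{-i/4}K .
\]
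Summing over $i\ge j$, we get $\bar h-\bar h*\varrho_j=h_1+h_2$ with $\|h_1\|_{L^1}\le C2^{-j/4}K$ and $\|h_2\|_{L^2}^2\le CR^N2^{-j/4}K$. Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{The non-cutoff case}

The next two lemmas are used only for Theorem~\ref{theo:nc}, and we assume that $B$ is as in that theorem. Then $S(z)=c_S|z|^\gamma$, and $c_S>0$ because $N+\gamma>0$.

\begin{lemma}\label{lem:cacc}
Let $\psi$ be admissible and vanish on $[k,\infty)$. Let $R\ge1$, $\ell\in(0,1]$ and $r+2\ell\le2R$. Let $\1_{B_r}\le\zeta\le\1_{B_{r+\ell}}$ be smooth, with $|\nabla^i\zeta|\le C\ell^{-i}$ for $i=1,2$. If $\phi=\zeta^{N+2}(2+\varphi)$ and $[\varphi]_1\le1$, then
\[
\cR_\psi(g,\phi)\le-\cD(g)+C\ell^{-N}R^2\,\|g\|_{L^1_2}\,|\{v\in B_{r+2\ell}:\ g<k\}|,
\]
where
\[
\cD(g)=\int_{B_r}\iint_{|v'-v|\le\ell}\bar B\,g'_*\,\Gamma(g,g')\,d\sigma\,dv_*\,dv .
\]
\end{lemma}

\begin{proof}
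We split~\eqref{eq:R} according to the length of the jump $|v'-v|$. We shall use twice that
\begin{equation}\label{eq:rate}
|z|^{\gamma+\nu}\ell^{-\nu}\le C\ell^{-N}R^2\langle v_*\rangle^2\qquad\text{if }|z|=|v-v_*|\ge\ell,\ |v|\le2R .
\end{equation}

For $|v'-v|>\ell$, the right side of~\eqref{eq:id} is at most $\phi'\1_{g'<k}$. After the change of variables~\eqref{eq:cv}, the constraint becomes $|z|\tan(\theta/2)>\ell$. The angular integral of the kernel is then at most $C|z|^{\gamma+\nu}\ell^{-\nu}\1_{|z|>\ell}$, and~\eqref{eq:rate} applies.

For $|v'-v|\le\ell$, the term containing $\Gamma$ is at most $-\cD(g)$, by the pre-postcollisional change of variables. The corresponding part of $\psi(g)\cT\phi$ vanishes unless $v\in B_{r+2\ell}$ and $g(v)<k$. It remains to bound this part of $\cT\phi$. Note that $|\nabla^i\phi|\le C\ell^{-i}\zeta^{N+2-i}$ for $i=1,2$.

If $|z|\ge\ell$, only angles $\theta\le C\ell/|z|$ occur. Then~\eqref{eq:taylor} gives the bound $C|z|^{\gamma+\nu}\ell^{-\nu}$, and~\eqref{eq:rate} applies again. If $\omega:=|z|/\ell<1$, then~\eqref{eq:taylor} and Young's inequality give
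\[
|\cT\phi|\le C|z|^\gamma\omega\,(\zeta(v)+\omega)^{N+1}\le|z|^\gamma\big(c_S\zeta^{N+2}+C\omega^{N+2}\big)\le S\phi+C\ell^{-N}.
\]
The term $\psi(g)S\phi$ is absorbed in~\eqref{eq:R}, because $(g\dot\psi(g)-\psi(g))S\phi\le-\psi(g)S\phi$.
\end{proof}

\begin{lemma}\label{lem:coer}
Suppose that $|\{v\in B_{R_1}:g\ge a_1\}|\ge a_1$. There is $c_2>0$, depending only on $N,B,R_1,a_1$, with the following property. If $R\ge1$, $|v|\le2R$, $\delta\le c_2$ and $|\{g<k\}\cap B(v,\delta)|\le c_2R^{-N}\delta^N$, then
\[
\iint_{|v'-v|\le\delta}\bar B\,g'_*\,\1_{g'\ge k}\,d\sigma\,dv_*\ge c_2R^{-N}\delta^{-\nu}.
\]
\end{lemma}

\begin{proof}
We use Carleman's variables $w=v'_*-v\in\R^N$ and $h=v'-v\in w^\perp$. They satisfy
\[
d\sigma\,dv_*=2^{N-1}|w|^{-1}|v-v_*|^{2-N}dh\,dw,\qquad\tan(\theta/2)=|h|/|w| .
\]
For $|h|\le|w|$ this gives $\bar B\,d\sigma\,dv_*\ge c\,|w|^{\gamma+\nu}|h|^{1-N-\nu}dh\,dw$.

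There is a set $W$ of measure at least $a_1/2$ on which $g(v+w)\ge a_1$ and $c\le|w|\le CR$. On it $|w|^{\gamma+\nu}\ge cR^{-N}$. The pairs $(w,h)$ with $w\in W$ and $\delta/2<|h|<\delta$ have measure at least $c\,\delta^{N-1}$. By rotation invariance, the $h$-marginal of $\1_{|w|\le CR}\,dh\,dw$ is a constant times $R^N|h|^{-1}$ times Lebesgue measure on $\R^N$. Among our pairs, those with $g(v+h)<k$ therefore have measure at most $Cc_2\delta^{N-1}$. For $c_2$ small at least half of the pairs remain, and the estimate follows.
\end{proof}

\section{Proof of the unconditional lower bound}\label{sec:main}

\begin{definition}\label{def:ren}
A renormalized solution on $[0,T)$ is a function $f\ge0$, weakly continuous in time with values in $L^1(\T^N\times\R^N)$ and with bounded total mass and energy, such that
\[
\iiint\psi(f)\,D\phi\,dv\,dx\,dt+\iint\cR_\psi(f,\phi)\,dx\,dt\ge0
\]
for every admissible $\psi$ and every $0\le\phi\in C_c^\infty((0,T)\times\T^N\times\R^N)$.
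\end{definition}

This is the inequality $D\beta(f)\ge\dot\beta(f)Q(f,f)$ of~\cite{AV}, for the concave function $\beta=\psi(0)-\psi$. Requiring it only for strictly convex $\psi$ gives the same notion, since it is linear in $\psi$.

Let $s$ be a Lebesgue point of $t\mapsto\psi(f(t))\in L^1_{\rm loc}$. Almost every $s$ is such a point, and initial times are always chosen among them. For every $t\in(s,T)$ and every smooth $\phi\ge0$ with compact support in $v$,
\begin{equation}\label{eq:int}
\Big[\iint\psi(f)\phi\,dx\,dv\Big]_s^t\le\int_s^t\!\!\iint\psi(f)\,D\phi+\int_s^t\!\!\int\cR_\psi(f,\phi).
\end{equation}
This is clear when $t$ is also a Lebesgue point. It extends to every $t$ because $f\mapsto\iint\psi(f)\phi$ is weakly lower semicontinuous.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The hypotheses are invariant under time translation. We may therefore assume $\tau\le1$ and prove~\eqref{eq:main} at $t=\tau$.
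\smallskip

\noindent{\bf Step 1: The near-vacuum set.}
By~\eqref{eq:global}, there are $R_1\ge1$ and $a_1\in(0,1)$ such that for all $t$
\begin{equation}\label{eq:mass}
|\{(x,v)\in\T^N\times B_{R_1}:\ f(t)\ge a_1\}|\ge a_1 .
\end{equation}
Indeed, we can choose successively $R_1$, $A$ and $a_1$ so that each of the sets $\{|v|\ge R_1\}$, $\{f>A\}$ and $\{|v|<R_1,\ f<a_1\}$ carries a mass of at most $m/4$. The remaining set has measure at least $m/(4A)$, and we decrease $a_1$ if necessary.

Choose $R_0\ge R_1$ and $\phi\in C_c^\infty(B_{R_0})$ with $0\le\phi\le1$, $\int\phi\,dv=1$, and $\phi\ge c_\phi>0$ on $[-2/\tau,2/\tau]^N$. Put
\[
\beta=\frac{a_1}{2|B_{R_1}|},\qquad\kappa=\frac{\beta c_\phi}4,\qquad\alpha=\min\Big(\frac{a_1}2,\kappa\Big).
\]
Let $\theta_0$ and $C_1$ be given by Proposition~\ref{prop:fixed}. Until the end of Step~4, $\lambda$ is a large integer. Let $V_\lambda$ be the set of $(t,x)\in[0,\tau]\times\T^N$ at which $f(t,x,\cdot)$ violates~\eqref{eq:nonvac}. Let $Z_\lambda$ be the set at which it violates~\eqref{eq:bal}. The sets $V_\lambda$ decrease with $\lambda$, and~\eqref{eq:mass} gives
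\begin{equation}\label{eq:beta}
|\{x:\ (t,x)\notin V_\lambda\}|\ge\beta\qquad\text{for all }t .
\end{equation}

We apply~\eqref{eq:int} and Lemma~\ref{lem:R} to $\psi_{a,1}$, with a cutoff in $v$ equal to $1$ on $B_R$ and supported in $B_{2R}$. Since $|\dot\psi_{a,1}|\ge c/a$ on $[0,a]$, we obtain
\begin{equation}\label{eq:diss}
\int_0^\tau\!\!\int_{\T^N}\!\int_{B_R}Q^+_{\theta_0}(f,f)\,\1_{f<a}\le C\,a\,R^{N+1}\qquad(a>0,\ R\ge1).
\end{equation}
By Chebyshev's inequality, $|Z_\lambda|\le\sum_kC\lambda^{-1}k^{-2}\le C/\lambda$.

Now set $u=\psi_{a,\lambda}(f)$ with $a=e^{-C_1\lambda R_0^2}$, and $\bar u=\int u\,\phi\,dv$. Proposition~\ref{prop:fixed}, the bound on $|Z_\lambda|$ and~\eqref{eq:psi} give
\begin{equation}\label{eq:offV}
\iint_{([0,\tau]\times\T^N)\setminus V_\lambda}\bar u\,dx\,dt\le\frac C\lambda .
\end{equation}
Fix an integer $C_2\ge C_1R_0^2+1$. By~\eqref{eq:psi} again,
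\begin{equation}\label{eq:onV}
\bar u\ge(1-1/\lambda)(1-\alpha)\ge1-2\kappa\qquad\text{on }V_{C_2\lambda}.
\end{equation}

\noindent{\bf Step 2: Large scales.}
Choose $j$ with $2^j\le\lambda^{p/(N+3)}<2^{j+1}$. We claim that for $\lambda$ large
\begin{equation}\label{eq:low}
\bar u*\varrho_j\le1-3\kappa\qquad\text{on }[\tau/2,\tau]\times\T^N .
\end{equation}
Fix $(t,x_0)$ in this set. The function
\[
\varphi(s,x,v)=\varrho_j\big(x_0-x-(t-s)v\big)\,\phi(v)
\]
satisfies $D\varphi=0$, $\varphi\le C2^{jN}\phi$ and $[\varphi]_{R_0}\le C2^{j(N+2)}$ for $s\in[0,t]$. By~\eqref{eq:int} and Lemma~\ref{lem:R}, for almost every $s\in[0,\tau/4]$,
\[
(\bar u*\varrho_j)(t,x_0)\le\iint u(s)\varphi(s)\,dx\,dv+C2^{j(N+2)}\lambda^{-p}.
\]
The function $x\mapsto\int\varphi(s,x,v)\,dv$ is a probability density on $\T^N$. It is at least $c_\phi$, because $t-s\le1$ and $(t-s)[-2/\tau,2/\tau]^N$ contains a unit cube. By~\eqref{eq:beta}, the points $x$ with $(s,x)\in V_\lambda$ contribute at most $1-\beta c_\phi=1-4\kappa$ to the integral. By~\eqref{eq:offV}, the other points contribute at most $C2^{jN}/\lambda$ on average in $s$. Since $2^{j(N+2)}\lambda^{-p}\to0$, this proves~\eqref{eq:low}.
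\smallskip

\noindent{\bf Step 3: Small scales.}
Let $d(\lambda,t)=|V_\lambda\cap([t,\tau]\times\T^N)|$, and let $\tau/2\le t_1<t_2<\tau$. By~\eqref{eq:offV} we can choose $s\in(t_1,t_2)$ with
\[
\int\bar u(s)\,dx\le C\,\frac{d(\lambda,t_1)+\lambda^{-1}}{t_2-t_1}.
\]
We use~\eqref{eq:int} and Lemma~\ref{lem:R} with the test functions $\phi\,(2+\varphi)$, where $[\varphi]_1\le1$. This shows that $h=u\phi$ satisfies~\eqref{eq:avhyp} with $K=3\int\bar u(s)\,dx+C\lambda^{-p}$. By~\eqref{eq:onV} and~\eqref{eq:low}, we have $\bar u-\bar u*\varrho_j\ge\kappa$ on $V_{C_2\lambda}\cap\{t\ge t_2\}$. Lemma~\ref{lem:av} gives
\[
d(C_2\lambda,t_2)\le\frac C{t_2-t_1}\,\lambda^{-p/(4N+12)}\big(d(\lambda,t_1)+\lambda^{-p}\big).
\]
We start from $d\le1$ and apply this inequality $4N+12$ times, with equally spaced times between $\tau/2$ and $3\tau/4$. As $d$ is nonincreasing in $\lambda$, we obtain
\begin{equation}\label{eq:vac}
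d(\lambda,3\tau/4)\le C\lambda^{-p}.
\end{equation}

\noindent{\bf Step 4: Large velocities at a fixed time.}
Let $R\ge1$ and $u_R=\psi_{a,\lambda R^2}(f)$, now with $a=e^{-4C_1\lambda R^2}$. By Proposition~\ref{prop:fixed}, we have $\int_{B_{2R}}u_R\,dv\le CR^N/\lambda$ outside $V_\lambda\cup Z_\lambda$. In view of~\eqref{eq:vac}, we can choose $s\in(3\tau/4,\tau)$ with $\iint_{\T^N\times B_{2R}}u_R(s)\le C\lambda^{-p}R^N$. We apply~\eqref{eq:int} and Lemma~\ref{lem:R} between $s$ and $\tau$, with the cutoff used for~\eqref{eq:diss}. Since $\gamma\le2p$,
\[
\iint_{\T^N\times B_R}u_R(\tau)\le C\lambda^{-p}R^N+C(\lambda R^2)^{-p}R^{N+\gamma}\le C\lambda^{-p}R^N .
\]
By~\eqref{eq:psi}, we have $u_R\ge1/2$ wherever $f<e^{-(4C_1+1)\lambda R^2}$.

After a change of $\lambda$ and $C$, we have thus proved
\[
|\{(x,v)\in\T^N\times B_R:\ f(\tau)<e^{-\lambda R^2}\}|\le C\lambda^{-p}R^N
\]
for all $\lambda>0$, the estimate being trivial for bounded $\lambda$. Summing over $B_1$ and the dyadic shells which meet $B_R$ gives~\eqref{eq:main}.
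\end{proof}

\section{Proof of the lower bound in the cutoff case}\label{sec:cut}

\begin{definition}\label{def:mild}
Let $\nu<0$. A function $f\ge0$ is a mild solution if, along almost every characteristic $t\mapsto(t,x+tv,v)$, the functions $L[f]$ and $Q^+(f,f)$ are locally integrable and, for $s<t$,
\begin{equation}\label{eq:duham}
f(t)=f(s)\,e^{-\int_s^tL[f]}+\int_s^te^{-\int_{s'}^tL[f]}\,Q^+(f,f)(s')\,ds' .
\end{equation}
\end{definition}

A mild solution satisfying~\eqref{eq:global} is a renormalized solution. It is continuous in time with values in $L^1$ by Vitali's theorem. The inequality of Definition~\ref{def:ren} holds as an equality, by~\eqref{eq:Rcut} and the chain rule along characteristics.

\begin{proof}[Proof of Theorem~\ref{theo:cut}]
Again we may take $t=\tau\le1$. Let $t_0=\tau/2$. Fix an integer $R\ge1$ and let $|v|\le R$.

Choose $(z,\sigma)$ uniformly at random among the pairs with $R\le|z|\le2R$ whose angle lies in $[\pi/4,3\pi/4]$. Put $a^\pm=(\pm|z|\sigma-z)/2$. For $v_*=v-z$ we have $v'=v+a^+$ and $v'_*=v+a^-$. Since $R^{N+\gamma}\ge1$,
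\[
Q^+(g,g)(v)\ge c\,\mathbb E\big[g(v+a^+)\,g(v+a^-)\big].
\]
By~\eqref{eq:jac}, each of $a^\pm$ has a density bounded by $CR^{-N}\1_{B_{2R}}$.

We insert this inequality in~\eqref{eq:duham}, with a collision time $s_1$ uniform in $[7\tau/8,\tau]$. We do the same independently for each of the two resulting factors, with collision times uniform in $[t_0,5\tau/8]$. We then follow each of the four resulting factors back to time $t_0$, using the first term of~\eqref{eq:duham}. This produces a random tree with seven edges and four leaves $(X_i,V_i)\in\T^N\times B_{5R}$. For almost every $(x,v)$,
\[
f(\tau,x,v)\ge c\,\mathbb E\Big[e^{-W}\prod_{i=1}^4f(t_0,X_i,V_i)\Big],
\]
where $W$ is the sum of the integrals of $L[f]$ along the edges. Null sets cause no difficulty: for fixed random parameters, each point of the tree is a measure-preserving function of $(x,v)$. Moreover a translation of $x$ translates the whole tree. Minkowski's inequality and~\eqref{eq:freq} therefore give
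\begin{equation}\label{eq:W}
\|\mathbb E\,W\|_{L^q(\T^N_x)}\le C\Lambda R^2\qquad\text{for almost every }v\in B_R .
\end{equation}

Each leaf has the form
\[
V=v+a_1+a_2,\qquad X=x-(\tau-t_0)v-(s_1-s_2)a_1-(s_2-t_0)(a_1+a_2).
\]
Here $a_1,a_2$ are independent increments as above, and $\tau/4\le s_1-s_2\le1$. The pair $(a_1,a_1+a_2)$ has density at most $CR^{-2N}$. A ball of radius $2R$ meets at most $CR^N$ unit cells. Hence $(X,V)$ has density at most $CR^{-N}$ on $\T^N\times B_{5R}$, for every $(x,v)$.

By Theorem~\ref{theo:main} at time $t_0$, the probability that $f(t_0,X_i,V_i)<e^{-\lambda\langle V_i\rangle^2}$ for some $i$ is at most $C/\lambda$. We fix $\lambda=2C$. The complementary event $G$ has probability at least $1/2$. Jensen's inequality on $G$ gives
\[
f(\tau,x,v)\ge e^{-CR^2}\,\mathbb E\big[e^{-W}\1_G\big]\ge\tfrac12\,e^{-CR^2}e^{-2\,\mathbb E W}.
\]
We conclude by~\eqref{eq:W}, taking for $R$ the smallest positive integer with $R\ge|v|$.
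\end{proof}

\section{Proof of the lower bound in the non-cutoff case}\label{sec:nc}

We work under the hypotheses of Theorem~\ref{theo:nc}, with $\tau\le1$. The proof of~\eqref{eq:mass}, applied to~\eqref{eq:local}, shows that the hypothesis of Lemma~\ref{lem:coer} holds for almost every $(t,x)$. The next proposition removes a sufficiently small exceptional set. Its threshold does not depend on the level $a$.

\begin{proposition}\label{prop:dg}
There is $C_3$ such that the following holds for all $a>0$, $R\ge1$ and $0\le t_0<t_0+\Delta<\tau$. If
\[
\big|\{f<2a\}\cap([t_0,\tau]\times\T^N\times B_{R+\Delta})\big|\le\Big(\frac\Delta{2R}\Big)^{C_3},
\]
then $f\ge a$ almost everywhere on $[t_0+\Delta,\tau]\times\T^N\times B_R$.
\end{proposition}

\begin{proof}
Put $k_n=a(1+2^{-n})$, $r_n=R+2^{-n}\Delta$ and $t_n=t_0+(1-2^{-n})\Delta$, and let
\[
A_n=\big|\{f<k_n\}\cap([t_n,\tau]\times\T^N\times B_{r_n})\big| .
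\]
This sequence is nonincreasing, and we must show that it tends to $0$. We write $X_n$ for any quantity of the form $(2^{n+1}R/\Delta)^C$.

Let $\psi_n$ vanish on $[k_n,\infty)$, with $2a\ddot\psi_n$ a continuous probability density supported in $[k_{n+1},k_n]$ and symmetric about the midpoint. Then $\psi_n$ is admissible, and
\begin{equation}\label{eq:psin}
\psi_n(y)\ge2^{-n-3},\qquad\Gamma_n(y,w)\ge2^{-n-3}\qquad\text{if }y\le k_{n+1},\ w\ge k_n .
\end{equation}
We apply Lemma~\ref{lem:cacc} to $\psi_n$ with $r=r_{n+1}$ and $\ell=\ell_n=2^{-n-2}\Delta$, so that $r+2\ell=r_n$. Let $\cD_n$ be the corresponding functional and let $h=\zeta^{N+2}\psi_n(f)$. We can choose $s\in(t_n,t_{n+1})$ with $\iint h(s)\le X_nA_n$. Then~\eqref{eq:int} shows that $h$ satisfies~\eqref{eq:avhyp} with $K=X_nA_n$, and that
\begin{equation}\label{eq:Dn}
\int_{t_{n+1}}^\tau\!\int_{\T^N}\cD_n(f)\,dx\,dt\le X_nA_n .
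\end{equation}

By~\eqref{eq:avhyp} with $\varphi=0$, we have $\bar h*\varrho_j\le C2^{jN}K$. Given $\kappa\le1$, we use Lemma~\ref{lem:av} with the largest $j$ such that $C2^{jN}K\le\kappa$. This gives
\[
|\{\bar h>2\kappa\}|\le X_n\,\kappa^{-3}A_n^{1+1/(4N)}.
\]
If there is no such $j\ge0$, the same bound follows from Chebyshev's inequality.

Let $\delta\le\min(c_2,\ell_{n+1})$. By the last bound and~\eqref{eq:psin}, we have
\[
|\{v\in B_{r_{n+1}}:\ f(t,x,v)<k_{n+1}\}|\le c_2R^{-N}\delta^N
\]
for all $(t,x)\in[t_{n+1},\tau]\times\T^N$ outside a set of measure $X_n\delta^{-3N}A_n^{1+1/(4N)}$. At such a point, Lemma~\ref{lem:coer} applies to every $v\in B_{r_{n+2}}$, with $k=k_{n+1}$. Together with~\eqref{eq:psin} at rank $n+1$, it gives
\[
|\{v\in B_{r_{n+2}}:\ f<k_{n+2}\}|\le X_n\,\delta^\nu\,\cD_{n+1}(f).
\]
Using~\eqref{eq:Dn} at rank $n+1$, we conclude that
\[
A_{n+2}\le X_n\big(\delta^\nu A_n+\delta^{-3N}A_n^{1+1/(4N)}\big).
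\]
For larger $\delta$ this also holds, since $A_{n+2}\le A_n$. The choice $\delta=A_n^{1/(24N^2)}$ gives
\[
A_{n+2}\le X_nA_n^{1+\nu/(24N^2)}.
\]
This superlinear recursion forces $A_n\to0$ when $A_0\le(\Delta/(2R))^{C_3}$ with $C_3$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:nc}]
It is enough to treat $t=\tau\le1$. Condition~\eqref{eq:local} implies~\eqref{eq:global}. By Theorem~\ref{theo:main}, Proposition~\ref{prop:dg} applies with $R=1$, $t_0=\Delta=\tau/4$ and some small constant $a=a_0$. Hence $f\ge a_0$ on $[\tau/2,\tau]\times\T^N\times B_1$.

Let $\xi_n=2^{-n-4}$, $\rho_0=1$, $\tau_0=\tau/2$, and
\[
\rho_{n+1}=\sqrt2(1-2\xi_n)\rho_n,\qquad\tau_{n+1}=\tau_n+\tau\xi_n,\qquad a_{n+1}=\delta^{n+1}a_n^2,
\]
where $\delta>0$ is to be chosen. Then $\max(1,c\,2^{n/2})\le\rho_n\le2^{n/2}$ and $\tau_n\le3\tau/4$.

Suppose that $f\ge a_n$ on $[\tau_n,\tau]\times\T^N\times B_{\rho_n}$. Lemma~\ref{lem:spread} gives $Q^+_{\theta_0}(f,f)\ge c\,\xi_n^{2N}a_n^2$ on $[\tau_n,\tau]\times\T^N\times B_{\rho_{n+1}+\tau\xi_n}$. By~\eqref{eq:diss}, the part of this set where $f<2a_{n+1}$ has measure at most $(C\delta)^{n+1}$. For $\delta$ small, independently of $n$, this is below the threshold of Proposition~\ref{prop:dg} with $R=\rho_{n+1}$ and $\Delta=\tau\xi_n$. So $f\ge a_{n+1}$ on $[\tau_{n+1},\tau]\times\T^N\times B_{\rho_{n+1}}$.

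Since $\sum(n+1)2^{-n}<\infty$, we have $a_n\ge e^{-C2^n}$. Therefore $f\ge e^{-C\vv^2}$ almost everywhere on $[3\tau/4,\tau]\times\T^N\times\R^N$. By weak continuity the same bound holds at $t=\tau$.
\end{proof}

\section{Failure of the unconditional pointwise bound}\label{sec:counter}

We now prove Theorem~\ref{theo:counter}. For the kernel $B=|v-v_*|/(4\pi)$, we have $L[g]=|\cdot|*g$. The operator $Q^+$ is symmetric, and Carleman's representation reads
\begin{equation}\label{eq:carl}
Q^+(g,h)(v)=\frac1\pi\int_{\R^3}\frac{g(w)}{|v-w|}\int_{z\perp v-w}h(v+z)\,dz\,dw .
\end{equation}
In this integral
\begin{equation}\label{eq:en}
|v+z|^2=|v|^2+|w+z|^2-|w|^2 .
\end{equation}

\subsection{The barrier}

We shall choose, in this order, a large integer $k$, a large constant $C_*$, a small $a_0>0$, and finally $n$ large. Put $T=1/4$ and
\[
\var=n^{-40k},\qquad\eta=n^{-6}\var,\qquad s_1=n^{10}\var,\qquad A=n^{21}/\var .
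\]
For $t\in[0,T]$ and $x\in[-1/2,1/2)^3$, let
\[
s=T+\var-t,\qquad y=x+sv,\qquad E=|y|^2/\eta^2+n^2|v|^2 .
\]
The quantities $y$ and $E$ are constant along a characteristic as long as it stays in this cell. At fixed $(t,x)$, the functions $E$ and $|y|^2$ are collision invariants.

Set $\bar P=\ell=1$ when $s>s_1$. Set $\bar P=n^{16k}$ and $\ell=n\eta/s$ when $s\le s_1$. Define
\[
r(t)=a_0\bar P^2+A\eta^2\ell^2/s^2,\qquad\alpha(t)=C_*\int_0^tr .
\]
Since $A\eta^2=n^9\var$, we have $\int_0^Tr\le a_0/4+a_0n^{32k+10}\var+2/n$. Thus $0\le\alpha\le1$ when $a_0$ is small and $n$ is large.

The barrier is $U=F+H$, where
\[
F=A\,e^{\alpha(1+E)-2E}\,\1_{E\le n^2},\qquad H=a_0\,e^{\alpha\vv^2-2|v|^2}\,P\,e^{-n\vartheta}.
\]
Here $F$ bounds the cold cloud and $H$ bounds the rest of the gas. The factor $P$ makes room for particles slowed down or set in motion inside the cloud. It is defined by
\[
P=\max(1,\varpi),\quad\varpi=\Big(\frac{ns_1}{|y|+kn\eta}\Big)^k,\qquad\text{if }s\le s_1\text{ and }|v|\le n^{12},
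\]
and $P=1$ otherwise. Thus $P\le\bar P$. The factor $e^{-n\vartheta}$ describes absorption, with
\[
\vartheta=\min\Big\{\Big(2-\frac s\var\Big)^+\frac{|y|}\var,\ \Big(1-\frac{2n|x|}s\Big)^+\Big\}\in[0,1].
\]
We record four properties.
\begin{itemize}
\item[(a)] On the support of $F$ we have $|v|\le1$, $|y|\le n\eta$ and $|x|\le s+n\eta<1/2$. These characteristics never leave the cell, and $DF=C_*r(1+E)F$.
\item[(b)] If $P>1$, then $|y|<ns_1$ and $|v|\le n^{12}$, so the characteristic stays in the cell while $s\le s_1$. Hence $P$ is constant along characteristics, apart from an upward jump at $s=s_1$.
\item[(c)] If $s\le s_1$ and $F(t,x,\cdot)\not\equiv0$, then $|x|\le2s$. In that case $\varpi>1$ implies $|v|\le n^{11}+2$, so $P=\max(1,\varpi)$ for all $v$.
\item[(d)] At fixed $(t,x)$, $\vartheta$ is a concave, nondecreasing and $\var^{-1}$-Lipschitz function of $|y|$, vanishing at $0$. Since $|D(|x|/s)|\le|y|/s^2$, along characteristics
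\[
D\vartheta\le2n\,\var^{-2}|y|\;\1_{s<2\var,\ |x|<s/(2n)} .
\]
\end{itemize}

\begin{lemma}\label{lem:barrier}
If $k$ and $C_*$ are large enough, then for all large $n$ and all $0\le g\le F$,
\[
Q^+(g+H,g+H)\le C_*r\big((1+E)F+\vv^2H\big)+\tfrac12H\,L[g].
\]
Moreover $L[U]\le C_*r$ on $\{E\le1\}$.
\end{lemma}

\begin{proof}
We use only $0\le\alpha\le1$, so the constants $C$ below do not depend on $C_*$, $a_0$ or $n$.
\smallskip

\noindent{\bf Step 1: The term $Q^+(g,g)$.}
Let $\tilde F=Ae^{\alpha(1+E)-2E}$. This is a Maxwellian in $v$, so $Q^+(\tilde F,\tilde F)=\tilde FL[\tilde F]$. Completing the square gives $E\ge|v-v_c|^2/\omega^2$, for some $v_c(t,x)$ and some $\omega\le\eta/s\le\ell$. Hence
\begin{equation}\label{eq:LF}
L[\tilde F]\le CA\omega^4(1+E)\le Cr(1+E),\qquad\int\frac{\tilde F(w)}{|v-w|}\,dw\le CA\frac{\eta^2}{s^2}.
\end{equation}
Also $Q^+(F,F)$ vanishes where $E>2n^2$. Where $n^2<E\le2n^2$, we have $\tilde F\le Ae^{1-n^2}$ and $H\ge a_0e^{-4-n}$. So $(1+E)\tilde F\le H$ there for large $n$. Therefore
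\[
Q^+(g,g)\le Q^+(F,F)\le Cr\big((1+E)F+H\big).
\]

\noindent{\bf Step 2: The term $Q^+(H,H)$.}
We have $|y|\le|y'|+|y'_*|$, so $\vartheta\le\vartheta'+\vartheta'_*$ by~(d). Conservation of energy then gives
\[
Q^+(H,H)\le Ca_0\bar P^2\vv H\le Cr\vv H .
\]
Also $L[H]\le Ca_0\bar P\vv$. With~\eqref{eq:LF}, this proves the last assertion of the lemma.
\smallskip

\noindent{\bf Step 3: The mixed term.}
Let $F(w)>0$, $d=|v-w|$ and $z\perp v-w$. Since $|y(w)|\le n\eta$,
\begin{equation}\label{eq:y}
|y(v)|\le sd+n\eta,\qquad|y(v+z)|\ge s\sqrt{d^2+|z|^2}-n\eta .
\end{equation}
By~(d), $n\vartheta(v+z)\ge n\vartheta(v)-2n^{-4}$. Using also~\eqref{eq:en} and $|w|\le1$, we get
\[
J:=\int_{z\perp v-w}H(v+z)\,dz\le2e^2\,\frac{H(v)}{P(v)}\int_{z\perp v-w}P(v+z)\,e^{-|w+z|^2}dz .
\]
We claim that
\begin{equation}\label{eq:J}
J\le H(v)\Big(\frac\pi4d^2+C\ell^2\Big).
\end{equation}
For $s>s_1$ this is clear, since $P=\ell=1$.

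Let $s\le s_1$ and put $d_1=d+(k+1)\ell$. By~(c), the last integral is at most $\pi+\int\varpi(v+z)\,dz$. By~\eqref{eq:y},
\[
\int\frac{\varpi(v+z)}{\varpi(v)}\,dz\le2\pi d_1^k\int_d^\infty\frac{\rho\,d\rho}{(\rho+(k-1)\ell)^k}\le\frac{2\pi}{k-2}\Big(\frac{k+1}{k-1}\Big)^{k-2}d_1^2\le\frac{2\pi e^2}{k-2}\,d_1^2 .
\]
Moreover $P(v)\ge\varpi(v)^{2/k}\ge n^2/d_1^2$. Hence
\[
J\le2e^2\Big(\frac\pi{n^2}+\frac{2\pi e^2}{k-2}\Big)d_1^2\,H(v).
\]
This gives~\eqref{eq:J} when $k$ is a large absolute constant and $n$ is large.

Finally~\eqref{eq:carl}, \eqref{eq:J} and~\eqref{eq:LF} give $2Q^+(g,H)\le\frac12HL[g]+CrH$.
\end{proof}

\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorem~\ref{theo:counter}]
Let $\chi$ be smooth on $[0,\infty)$, with $\1_{[0,1]}\le\chi\le\1_{[0,2]}$. We take the initial datum
\[
f_0=a_0e^{-2|v|^2}+Ae^{-4}\chi(E)\big|_{t=0}\le U(0),
\]
which satisfies~(ii). Let $\mathcal K$ be the set of continuous functions $f$ on $[0,T]\times\T^3\times\R^3$ with
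\[
Ae^{-5}\1_{E\le1}\le f\le U .
\]
It contains $Ae^{-4}\chi(E)$. For $f\in\mathcal K$, let $\tilde f$ solve
\[
D\tilde f+\tilde f\,L[f]=Q^+(f,f),\qquad\tilde f(0)=f_0 .
\]

We show that $\tilde f\in\mathcal K$. It is continuous and nonnegative. Along characteristics with $E\le1$, Lemma~\ref{lem:barrier} gives $\int_0^TL[f]\le\alpha(T)\le1$. This proves the lower bound.

For the upper bound let $g=\min(f,F)$. Then $f\le g+H$ and $g\ge Ae^{-5}\1_{E\le1}$. Suppose that $s<2\var$ and $|x|<s/(2n)$. Then $E\le1$ on the ball of velocities with centre $-x/s$ and radius $\eta/(2s)$. By convexity of the norm,
\[
L[g](v)\ge cA(\eta/s)^3\,|v+x/s|\ge c\,n^3\var^{-2}|y| .
\]
By~(d), we therefore have $nD\vartheta\le\frac12L[g]$ along all characteristics when $n$ is large. Using (a), (b) and Lemma~\ref{lem:barrier}, we obtain
\[
DU+U\,L[f]\ge C_*r\big((1+E)F+\vv^2H\big)+\tfrac12HL[g]\ge Q^+(f,f).
\]
Integration along characteristics gives $\tilde f\le U$.

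Next, $U\le C_ne^{-|v|^2}$. By~\eqref{eq:carl} and~\eqref{eq:en}, we have $Q^+(e^{-|\cdot|^2},e^{-|\cdot|^2/2})\le Ce^{-|v|^2/2}$. Also $e^{-|v|^2}L[e^{-|\cdot|^2/2}]\le Ce^{-|v|^2/2}$. With the norm $\|h\|=\sup_{x,v}e^{|v|^2/2}|h|$, it follows that
\[
\|\tilde f_1(t)-\tilde f_2(t)\|\le C'_n\int_0^t\|f_1-f_2\|\,dt'\qquad(f_1,f_2\in\mathcal K).
\]
The Picard iterates therefore converge on $[0,T]$ to a mild solution $f_n\in\mathcal K$.

Because of its Gaussian decay, $f_n$ conserves mass. Its mass is thus at least $m=a_0\int e^{-2|v|^2}dv$. At each time, $\iint F\le CA\eta^3n^{-3}=C\var^2$, and the set $\Sigma=\{F>0\}\cup\{P>1\}$ has measure at most $Cn^{69}\var^3$. So $\iint_\Sigma U\vv^2\le C\var^2$, while $\log U\le C\log n$. Outside $\Sigma$ we have $U\le a_0e^{1-|v|^2}$. Hence $\iint f_n(\vv^2+(\log f_n)^+)$ is bounded uniformly in $n$ and $t$. The elementary inequality $f\log_-f\le f|v|^2+e^{-|v|^2/2}$ completes the proof of~(i).

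Finally let $t=T$, so that $s=\var$. If $|x|\le\var/(4n)$ and $|v|\ge1/2$, then $|y|\ge\var/4$. Hence $F=0$ and $\vartheta\ge1/4$, and
\[
f_n(T,x,v)\le a_0e\,n^{16k}e^{-n/4}\le e^{-n/5}.
\]
This is~(iii), with $K=40k+2$.
\end{proof}

\section{Application to the existing Cauchy theory}\label{sec:app}

Let $\nu<0$, and let $f_0\ge0$ satisfy
\begin{equation}\label{eq:data}
0<\iint f_0\,(1+|v|^2+|\log f_0|)\,dx\,dv<\infty .
\end{equation}
The theory of DiPerna and Lions~\cite{DL,DL2} (see also~\cite[Chapter~5]{CIP}) provides a global solution in the sense of Definition~\ref{def:mild}. Its mass is constant, and its energy and its entropy $\iint f\log f$ never exceed their initial values. The next statement applies to every solution with these properties, however it was constructed.

\begin{corollary}
Every such solution satisfies~\eqref{eq:main} with $p=1$, for all $t\ge\tau>0$. If moreover $\gamma\ge0$ or $\Phi$ is mollified, then for all $t\ge\tau$ and almost all $v$,
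\[
\exp\Big(\int_{\T^N}\log f(t,x,v)\,dx\Big)\ge e^{-C\vv^2}.
\]
In that case, for every measurable $\Omega\subset\T^N$ of positive measure, we also have
\[
\frac1{|\Omega|}\int_\Omega f(t,x,v)\,dx\ge e^{-C\vv^2/|\Omega|}.
\]
The constants depend only on $N$, $B$, $\tau$, the mass of $f_0$ and the integral in~\eqref{eq:data}.
\end{corollary}

\begin{proof}
The listed properties imply~\eqref{eq:global}, by the bound on $f\log_-f$ used above. So Theorem~\ref{theo:main} applies. Under the additional assumption on $\Phi$, we have $\int L[f]\,dx\le CM\vv$. Theorem~\ref{theo:cut} with $q=1$ then gives $\int\log_-f\,dx\le C\vv^2$. This proves the first inequality. The second follows from Jensen's inequality on $\Omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R.~Alexandre, L.~Desvillettes, C.~Villani and B.~Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000), 327--355.

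\bibitem{AV} R.~Alexandre and C.~Villani, On the Boltzmann equation for long-range interactions, \emph{Comm. Pure Appl. Math.} 55 (2002), 30--70.

\bibitem{Br} M.~Briant, Instantaneous filling of the vacuum for the full Boltzmann equation in convex domains, \emph{Arch. Ration. Mech. Anal.} 218 (2015), 985--1041.

\bibitem{Ca} T.~Carleman, Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann, \emph{Acta Math.} 60 (1933), 91--146.

\bibitem{CIP} C.~Cercignani, R.~Illner and M.~Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CGSZ} X.~Chen, Y.~Guo, S.~Shen and Z.~Zhang, Sharp $H^s_x$ ill-posedness of the hard-sphere Boltzmann equation, arXiv:2606.01331.

\bibitem{DV} L.~Desvillettes and C.~Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, \emph{Invent. Math.} 159 (2005), 245--316.

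\bibitem{DL} R.~J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989), 321--366.

\bibitem{DL2} R.~J. DiPerna and P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality, \emph{Arch. Ration. Mech. Anal.} 114 (1991), 47--55.

\bibitem{DLM} R.~J. DiPerna, P.-L. Lions and Y.~Meyer, $L^p$ regularity of velocity averages, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 8 (1991), 271--287.

\bibitem{GPV} I.~M. Gamba, V.~Panferov and C.~Villani, Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation, \emph{Arch. Ration. Mech. Anal.} 194 (2009), 253--282.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame and R.~Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988), 110--125.

\bibitem{GI} J.~Guerand and C.~Imbert, Log-transform and the weak Harnack inequality for kinetic Fokker--Planck equations, \emph{J. Inst. Math. Jussieu} 22 (2023).

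\bibitem{HJKLP} L.~He, J.-C. Jiang, J.-I. Kim, D.~Lee and S.~Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.

\bibitem{HST} C.~Henderson, S.~Snelson and A.~Tarfulea, Self-generating lower bounds and continuation for the Boltzmann equation, \emph{Calc. Var. Partial Differential Equations} 59 (2020), arXiv:2005.13668.

\bibitem{IlSh} R.~Illner and M.~Shinbrot, The Boltzmann equation: global existence for a rare gas in an infinite vacuum, \emph{Comm. Math. Phys.} 95 (1984), 217--226.

\bibitem{IMS} C.~Imbert, C.~Mouhot and L.~Silvestre, Gaussian lower bounds for the Boltzmann equation without cutoff, \emph{SIAM J. Math. Anal.} 52 (2020), 2930--2944.

\bibitem{IS} C.~Imbert and L.~Silvestre, The weak Harnack inequality for the Boltzmann equation without cut-off, \emph{J. Eur. Math. Soc.} 22 (2020), 507--592.

\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, \emph{J. Math. Kyoto Univ.} 34 (1994), 391--427, 429--461.

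\bibitem{Mo} C.~Mouhot, Quantitative lower bounds for the full Boltzmann equation, Part I: Periodic boundary conditions, \emph{Comm. Partial Differential Equations} 30 (2005), 881--917, arXiv:math/0607541.

\bibitem{PW} A.~Pulvirenti and B.~Wennberg, A Maxwellian lower bound for solutions to the Boltzmann equation, \emph{Comm. Math. Phys.} 183 (1997), 145--160.

\end{thebibliography}

\end{document}
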